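\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,hyperref}

\newtheorem{theorem}{THEOREM}
\newtheorem{Lemma}{Lemma}
\newtheorem{Proposition}{PROPOSITION}
\newtheorem{corollary}{COROLLARY}
\theoremstyle{definition}
\newtheorem{assumption}{ASSUMPTION}
\newtheorem{Remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\bD}{\boldsymbol{\Delta}}
\newcommand{\bra}{\langle}
\newcommand{\ket}{\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\hl}{|\partial|}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\sn}{sn}
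\DeclareMathOperator{\arcosh}{arcosh}
\DeclareMathOperator{\dist}{dist}

\numberwithin{equation}{section}

\begin{document}

\title[The Larkin--Ovchinnikov phase]{The Larkin--Ovchinnikov phase of the spin-polarized BCS functional}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We minimize the BCS functional of a spin-polarized Fermi gas over all states, with no ansatz for the order parameter, at positive temperature and in the limit of small coupling. In one dimension we obtain the complete phase diagram. Between the normal and the uniform superfluid phase lies a region where the order parameter of every minimizer converges, locally and up to symmetries, to a periodic elliptic function, the Larkin--Ovchinnikov crystal. In two and three dimensions we show that translation invariance is broken at leading order, for some value of the imbalance, if and only if the temperature is below the tricritical value $T_*\approx 0.56\,T_c$. The proof turns the non-convex minimization into a linear program for the Lyapunov exponent of a Dirac operator. It also establishes the predicted phase diagram of the large $N$ Gross--Neveu functional.
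\end{abstract}

\maketitle

\section{Introduction}

Pairing in a Fermi gas is easiest when the two spin species have the same Fermi surface. Fulde and Ferrell \cite{FF} and Larkin and Ovchinnikov \cite{LO} predicted in 1964 that it can survive a mismatch of the two surfaces in a new form, with an order parameter that oscillates in space. Such phases are sought in superconductors, cold gases and dense quark matter; see \cite{CN} for a review. The theoretical phase diagrams rest on the comparison of candidate states, on expansions near a transition, or on numerics. Since the BCS functional is not convex, these methods do not decide whether a candidate is a global minimizer.

The purpose of this paper is to carry out the minimization without an ansatz. In one dimension we find the minimizers, to leading order in the coupling, at every positive temperature and every imbalance on the scale of the critical temperature. In two and three dimensions we find the exact temperature below which modulated states appear. We first describe what is known.

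\subsection{Translation-invariant states}

Consider spin $\frac12$ fermions with pair interaction $2\lambda V$ and chemical potentials $\mu_\pm=\mu\pm\delta_\mu$, where $\mu>0$. For $\delta_\mu=0$ the translation-invariant BCS functional has a paired minimizer exactly below the temperature $T_c$ determined by
\begin{equation}\label{tc}
\inf\operatorname{spec}\,(K_{T_c}(-i\nabla)+\lambda V)=0,\qquad K_T(p)=\frac{p^2-\mu}{\tanh\frac{p^2-\mu}{2T}},
\end{equation}
and $T_c$ is exponentially small in $1/\lambda$ \cite{HHSS,FHNS,HS}. For radial interactions, conditions under which translation invariance persists in an interval below $T_c$ are given in \cite{DGHL}.

The case $\delta_\mu>0$ was taken up by Freiji, Hainzl and Seiringer \cite{FHS}, whose work is our starting point. They extended the linear criterion to $\cosh(\delta_\mu/T)\le2$, and enclosed the transition between explicit curves otherwise. They observed numerically that their best bounds agree up to $\delta_\mu/T\approx1.91$, the tricritical point of \cite{Sa}. Lemm and Roos \cite{LR} recently proved that the transition is of first order at low temperature. Both papers admit only translation-invariant states.

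\subsection{Solvable models in one dimension}

With a linearized dispersion relation, the one-dimensional gap equation has periodic solutions given by elliptic functions. They were found for the Peierls problem in \cite{BGK,MF}, for superconductors in \cite{BT,MN}, and for the Gross--Neveu model in \cite{TU,STU}. The phase diagram of Theorem~\ref{thm:phases} below is the one predicted there. Belokolos \cite{Be} and Krichever \cite{Kr} exploited the fact that Peierls functionals of this kind depend only on spectral data. They showed that the extremals are finite-gap potentials, and \cite{Kr} determines the ground state of an integrable discrete chain at zero temperature. At half filling, dimerization of the Peierls chain is proved in \cite{KL,GKS}.

We use the spectral point of view of \cite{Be,Kr}. The additional observation is that the free energy is a \emph{linear} function of the Lyapunov exponent, and that only two constraints on the latter matter, both linear: the exponent and the density of states are non-negative. The dual of this linear program is an obstacle problem, reminiscent of the one in \cite{LL}. It gives a sharp lower bound for all order parameters, periodic or not.

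\section{Main results}

Let $d\in\{1,2,3\}$, and let $\sigma$ be the normalized uniform measure on $\Sp^{d-1}$, with $\Sp^0=\{\pm1\}$.

\begin{assumption}\label{as}
The potential $V\not\equiv0$ is non-positive, radial, bounded and compactly supported. The operator on $L^2(\sigma)$ with kernel $\int V(r)e^{i\sqrt\mu(\omega-\omega')\cdot r}dr$ has a simple lowest eigenvalue, with constant eigenfunction.
\end{assumption}

The second condition selects $s$-wave pairing. It holds if $\hat V(p)<0$ for $|p|\le2\sqrt\mu$, for instance. After rescaling $\lambda$ we may assume that the eigenvalue is $-1$.

Let $\Lambda=(\R/L\mathbb Z)^d$. A \emph{state} is an operator
$$
\Gamma=\begin{pmatrix}\gamma_+&\alpha\\ \alpha^*&1-\overline{\gamma_-}\end{pmatrix}
$$
on $L^2(\Lambda)\oplus L^2(\Lambda)$ with $0\le\Gamma\le1$ and $\Tr(1-\nabla^2)\gamma_\pm<\infty$. The BCS functional is
\begin{align}\nonumber
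\F(\Gamma)&=\sum_\pm\Tr(-\nabla^2-\mu_\pm)\gamma_\pm+T\Tr\big[\Gamma\ln\Gamma+(1-\Gamma)\ln(1-\Gamma)\big]\\
&\quad+2\lambda\int_\Lambda\int_{\R^d}V(r)\,|\alpha(X+\tfrac r2,X-\tfrac r2)|^2\,dr\,dX .
\end{align}
On translation-invariant states it corresponds to twice the functional of \cite{FHS}. The normal state $\Gamma_0$ is the minimizer for $\lambda=0$.

Throughout we fix $\vt>0$ and $h\ge0$ and set
$$
T=\vt T_c,\qquad \delta_\mu=hT_c,\qquad t=h/\vt=\delta_\mu/T .
$$
The thermodynamic limit is taken first: $o(1)$ denotes a quantity with $\lim_{\lambda\to0}\limsup_{L\to\infty}|o(1)|=0$. Energies are measured by
$$
F(\Gamma)=\frac{\F(\Gamma)-\F(\Gamma_0)}{\varrho\,T_c^2L^d},\qquad \varrho=\frac{|\Sp^{d-1}|\mu^{d/2-1}}{2(2\pi)^d},
$$
and a family of states is \emph{almost minimizing} if $F(\Gamma)\le\inf F+o(1)$. Lengths are measured in units of $1/\eps$, where $\eps=T_c/(2\sqrt\mu)$. With $j(r)=\int e^{i\sqrt\mu\,\omega\cdot r}d\sigma(\omega)$, the \emph{order parameter} of a state is defined by
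$$
\psi_\Gamma(\eps X)=\frac{2\lambda}{T_c}\int V(r)j(r)\,\alpha(X+\tfrac r2,X-\tfrac r2)\,dr .
$$
This is the local gap function, averaged over the Fermi sphere, in units of $T_c$.

Our results rest on the solution of an effective problem on the line. A \emph{stationary field} is a random complex function $\psi\in L^2_{\rm loc}(\R)$ with translation-invariant law and $\|\psi\|^2:=\Ex\int_0^1|\psi|^2<\infty$. A periodic function, shifted uniformly at random, is an example. For $\Im z>0$ let $(u_1,u_2)$ be the solution of
$$
Du=zu,\qquad D=\begin{pmatrix}-i\partial_x&\psi\\ \bar\psi&i\partial_x\end{pmatrix},
$$
that is square integrable at $+\infty$. The Lyapunov exponent is $\ell(z)=\Ex\ln|u_1(0)/u_1(1)|$. With $y_n=(2n+1)\pi\vt$, define
\begin{equation}\label{defE}
\E(\psi)=\|\psi\|^2\ln\vt+2\pi\vt\sum_{n\ge0}\Big[\frac{\|\psi\|^2}{y_n}-\sum_\pm\big(\ell(\pm h+iy_n)-y_n\big)\Big].
\end{equation}
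We shall see that the terms of the series are non-negative. Since $\ell(z)-\Im z$ is the logarithm of the modulus of the perturbation determinant of $D$ per unit length, \eqref{defE} is the usual quasi-classical free energy \cite{Ei}, written as a Matsubara sum.

Let $\psi_{0,B}\equiv B$ for $B\ge0$, and let
\begin{equation}
\psi_{A,B}(x)=(B-A)\,\sn\Big((A+B)x;\ \frac{B-A}{B+A}\Big)\qquad\text{for }0<A<B,
\end{equation}
where the second argument of the Jacobi function is the modulus.

\begin{theorem}\label{thm:main}
For every $\vt>0$ and $h\ge0$ the functional $\E$ attains its infimum $e_*$ over all stationary fields. There is a unique pair $(A,B)$ such that a stationary field is a minimizer if and only if it lies almost surely in
$$
\T=\{e^{i\theta}\psi_{A,B}(\,\cdot-x_0):\ \theta,x_0\in\R\}.
$$
\end{theorem}

From now on $(A,B)$ denotes this pair and $\psi_*=\psi_{A,B}$.

\subsection{Critical temperatures}

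The phase boundaries are expressed through
$$
w(x)=\sum_{n\ge0}\Big[\frac1{n+\frac12}-\frac{n+\frac12}{(n+\frac12)^2+(x/2\pi)^2}\Big],\qquad w_t(x)=\frac{w(x+t)+w(x-t)}2 .
$$
The equation $\ln(T_c/T)=w(t)$ describes the curve $T^{\rm i}_{\delta_\mu}$ of \cite{FHS}. We put
\begin{align*}
\kappa_d(t)&=\inf_{s\ge0}\int_{\Sp^{d-1}}w_t(s\omega_1)\,d\sigma(\omega),\\
\kappa^{\rm ti}(t)&=\inf_{s\ge0}\frac4\pi\int_0^1w_t(sx)\sqrt{1-x^2}\,dx,\\
\kappa^{\rm u}(t)&=\inf_{s\ge0}\frac2\pi\int_0^1w_t(sx)\arcosh(1/x)\,dx .
\end{align*}
In each case $w_t$ is averaged against a probability measure, and $\kappa_1(t)=\min w_t$. By Lemma~\ref{lem:w} below, $w''$ changes sign exactly once on $(0,\infty)$, at a point $t_*$. Numerically, $t_*\approx1.91$.

\begin{theorem}\label{thm:phases}
The minimizer of Theorem~\ref{thm:main} is
\begin{itemize}
\item[(i)] normal, $A=B=0$, if $\ln(1/\vt)\le\kappa_1(t)$;
\item[(ii)] crystalline, $0<A<B$, if $\kappa_1(t)<\ln(1/\vt)<\kappa^{\rm u}(t)$;
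\item[(iii)] uniform, $A=0<B$, in all other cases.
\end{itemize}
The interval in {\rm(ii)} is non-empty if and only if $t>t_*$.
\end{theorem}

Theorems~\ref{thm:main} and~\ref{thm:phases} are proved in Section~\ref{sec:eff}.

\begin{Remark}
For real $\psi$, the functional $\E$ is a multiple of the renormalized grand potential of a static condensate in the large $N$ Gross--Neveu model, with chemical potential $h$. The self-consistent kink crystal of \cite{TU,STU} is therefore its global minimizer in region (ii), and it is unique up to symmetries.
\end{Remark}

\subsection{The BCS functional in one dimension}

\begin{theorem}\label{thm:1d}
Let $d=1$ and let $V$ satisfy Assumption~\ref{as}. Then $\inf F=e_*+o(1)$. For every almost minimizing family and every $R>0$,
\begin{equation}\label{conv1}
\frac1{\eps L}\int_0^{\eps L}\inf_{\theta,x_0}\int_{-R}^R\big|\psi_\Gamma(X+x)-e^{i\theta}\psi_*(x-x_0)\big|^2dx\,dX=o(1).
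\end{equation}
\end{theorem}

In region (ii) the modulus of the order parameter is thus periodically modulated, as proposed in \cite{LO}. Translation-invariant states and the plane waves of \cite{FF} are both excluded there. The phase and the shift must be allowed to depend on $X$, because a slow drift costs no energy at this order.

\subsection{Two and three dimensions}

Let $e^{\rm ti}$ be the minimum of $\E$ over constant fields. It vanishes if and only if $\ln(1/\vt)\le\kappa^{\rm ti}(t)$; see \eqref{plane} below.

\begin{theorem}\label{thm:3d}
Let $d\le3$ and let $V$ satisfy Assumption~\ref{as}. Then $\inf F\ge e_*-o(1)$, and the infimum of $F$ over translation-invariant states is $e^{\rm ti}+o(1)$. Moreover:
\begin{itemize}
\item[(a)] In cases {\rm(i)} and {\rm(iii)} of Theorem~\ref{thm:phases}, and in particular whenever $t\le t_*$, one has $\inf F=e^{\rm ti}+o(1)$. For every almost minimizing family and every $R>0$,
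\begin{equation}\label{conv3}
\frac1{(\eps L)^d}\int_{[0,\eps L]^d}\inf_\theta\int_{|x|<R}\big|\psi_\Gamma(X+x)-e^{i\theta}B\big|^2dx\,dX=o(1).
\end{equation}
\item[(b)] If $t>t_*$, then $\kappa_d(t)<\kappa^{\rm ti}(t)$. For all $(\vt,h)$ in an open neighborhood of the set where $\kappa_d(t)<\ln(1/\vt)\le\kappa^{\rm ti}(t)$, there is a $c>0$ such that $\inf F\le e^{\rm ti}-c+o(1)$.
\end{itemize}
\end{theorem}

Part (b) uses the trial states of \cite{FF}. It shows that the whole translation-invariant transition line beyond $t_*$ is pre-empted by modulated states. The main point is part (a), which rules out every competitor. Together they locate the onset of the modulated phase.

\begin{corollary}\label{cor}
Let $d\le3$ and $T_*=e^{-w(t_*)}T_c\approx0.56\,T_c$. If $T\ge T_*$, the conclusions of Theorem~\ref{thm:3d}{\rm(a)} hold for every $h\ge0$. If $T<T_*$, there is an open interval of values of $h$ for which no family of translation-invariant states is almost minimizing.
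\end{corollary}

Theorems~\ref{thm:1d} and~\ref{thm:3d} and the corollary are proved in Section~\ref{sec:weak}.

\begin{Remark}
These statements about $\F$ concern the leading order as $\lambda\to0$ with $T/T_c>0$ fixed. For $d=2,3$ we do not determine the pattern inside the modulated phase. Its extent is only enclosed between region (b) and region (ii).
\end{Remark}

\section{Preliminaries and proof of Theorems \ref{thm:main} and \ref{thm:phases}}\label{sec:eff}

We write $z=E+iy$ with $y>0$. The operator $\hl=\sqrt{-d^2/dE^2}$ acts on functions of $E$, so that $e^{-y\hl}$ is convolution with the Poisson kernel.

\subsection{The shape of $w_t$}

\begin{Lemma}\label{lem:w}
There is an $x_t\ge0$ such that the even function $w_t$ is strictly decreasing on $[0,x_t]$ and strictly increasing on $[x_t,\infty)$. The function $w''$ has exactly one sign change $t_*$ on $(0,\infty)$, and $x_t=0$ if and only if $t\le t_*$.
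\end{Lemma}

\begin{proof}
In terms of the digamma function, $w(x)=\Re\Psi(\frac12-\frac{ix}{2\pi})-\Psi(\frac12)$. Thus $w$ is real analytic, it grows logarithmically, and $w'\to0$ at infinity. By its definition it increases with $|x|$. Let $\rho(s)=(2\cosh\frac s2)^{-2}$. The residue theorem gives $\int\rho(s)(z-s)^{-1}ds=(2\pi i)^{-1}\Psi'(\frac12-\frac{iz}{2\pi})$, and hence
$$
w_t=\rho*\tfrac12\ln|x^2-t^2|+{\rm const}.
$$
The logistic density $\rho$ is a P\'olya frequency function. By Schoenberg's theorem, convolution with $\rho$ does not increase the number of sign changes of a bounded function \cite{Ka}. Truncating and passing to the limit, we see that $w_t-c$ has at most four sign changes for every $c\in\R$. If $w_t(x_2)>\max\{w_t(x_1),w_t(x_3)\}$ for some $0\le x_1<x_2<x_3$, a suitable $c$ would produce six. Together with analyticity this proves the first claim.

Similarly, $w''$ is the limit of $\rho*\big[(\eta^2-x^2)/(\eta^2+x^2)^2\big]$ as $\eta\to0$, so it has at most two sign changes. As $w''(0)>0$ and $w'(0)=w'(\infty)=0$, there is a $t_*$ such that $w'$ increases strictly on $[-t_*,t_*]$ and decreases strictly on $[t_*,\infty)$. For small $x>0$, the quantity $2w_t'(x)=w'(t+x)-w'(t-x)$ is therefore positive if $t<t_*$ and negative if $t>t_*$. The case $t=t_*$ follows by letting $t\uparrow t_*$.
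\end{proof}

\subsection{The Lyapunov exponent}

This subsection is the Dirac version of the theory of Johnson and Moser \cite{JM} and Kotani \cite{Ko}; see also \cite{DJ}. We include proofs because our fields need not be bounded or ergodic. We use the Riccati variables familiar from \cite{SM}.

Let $\psi\in L^2_{\rm loc}(\R)$. If $Du=zu$, then $a=u_2/u_1$ and $b=u_1/u_2$ solve
\begin{equation}\label{ric}
a'=-2iza+i\bar\psi+i\psi a^2,\qquad b'=2izb-i\psi-i\bar\psi b^2 ,
\end{equation}
and consequently
\begin{equation}\label{mod}
\begin{aligned}
(|a|^2)'&=4y|a|^2+2(1-|a|^2)\Im(\psi a),\\
(|b|^2)'&=-4y|b|^2-2(1-|b|^2)\Im(\bar\psi b).
\end{aligned}
\end{equation}
The closed unit disc is invariant for the first equation run backwards. Starting from $0$ at a point that tends to $+\infty$, we obtain a solution on $\R$ with $|a|\le1$. Any such solution gives a solution of $Du=zu$ through $u_1'=i(z-\psi a)u_1$ and $u_2=au_1$. The identity $(|u_1|^2-|u_2|^2)'=-2y|u|^2$ shows that $u$ is square integrable at $+\infty$ and that $|a|<1$. Since the Wronskian of two solutions is constant, $a$ is unique.

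From now on $a(x,z)$ is this solution, and $b(x,z)$ is the unique solution of the second equation in the unit disc, which belongs to $-\infty$. Both are analytic in $z$. By uniqueness and the Arzel\`a--Ascoli theorem, they converge locally uniformly in $x$ when the potentials converge weakly in $L^2_{\rm loc}$. Put
$$
g=\frac{1+ab}{1-ab},\qquad f_+=\frac{2a}{1-ab},\qquad f_-=\frac{2b}{1-ab}.
$$
Then $\Re g>0$, and \eqref{ric} gives $(\ln(1-ab))'=i(\bar\psi b-\psi a)$ as well as
\begin{equation}\label{eil}
f_+'=-2izf_++2i\bar\psi g,\qquad f_-'=2izf_--2i\psi g,\qquad g^2-f_+f_-=1 .
\end{equation}

For a stationary field write $\bra\,\cdot\,\ket=\Ex\int_0^1\cdot\ dx$ and $k(z)=z-\bra\psi a\ket$. Then $\ell=\Im k$.

\begin{Lemma}\label{lem:lyap}
For every stationary field, $dk/dz=\bra g\ket$ and
\begin{gather}\label{lab}
\frac{\ell(z)}y=\Big\bra\frac{1+|a|^2}{1-|a|^2}\Big\ket=\Big\bra\frac{1+|b|^2}{1-|b|^2}\Big\ket,\\
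\label{kot}
\frac{\ell(z)}y-\Re k'(z)\ge\frac14\bra|a-\bar b|^2\ket .
\end{gather}
The boundary value $\ell(E)=\ell(E+i0)$ satisfies
\begin{equation}\label{rep}
k(z)=z+\frac1\pi\int\frac{\ell(E')\,dE'}{E'-z},\qquad \int\ell=\frac\pi2\|\psi\|^2,\qquad 0\le\ell(E)\le\sqrt2\,\|\psi\| .
\end{equation}
\end{Lemma}

\begin{proof}
If a stationary process and its derivative are integrable, the derivative has mean zero. Apply this to $\ln(1+\eta-|a|^2)$ and $\ln(1+\eta-|b|^2)$, use \eqref{mod}, and let $\eta\downarrow0$. By monotone and dominated convergence,
\begin{equation}\label{ima}
-\Im\bra\psi a\ket=2y\Big\bra\frac{|a|^2}{1-|a|^2}\Big\ket,\qquad -\Im\bra\bar\psi b\ket=2y\Big\bra\frac{|b|^2}{1-|b|^2}\Big\ket .
\end{equation}
In particular $(1-ab)^{-1}$ is integrable. Applying the same principle to $\ln(1-ab)$ gives $\bra\psi a\ket=\bra\bar\psi b\ket$, and \eqref{lab} follows. The function $\dot a=\partial_za$ is bounded by $1/y$, and \eqref{ric} implies
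$$
\Big(\frac{b\dot a}{1-ab}\Big)'=-i(g-1)-i\psi\dot a .
$$
Taking means yields $k'=\bra g\ket$. If we average the two expressions in \eqref{lab}, the left side of \eqref{kot} becomes the mean of
$$
\frac{1-|ab|^2}{(1-|a|^2)(1-|b|^2)}\,\frac{|a-\bar b|^2}{|1-ab|^2}\ge\frac{|a-\bar b|^2}4 .
$$

By \eqref{ima} and the Schwarz inequality, $\bra|a|^2\ket^{1/2}\le\|\psi\|/2y$. Hence $k(z)-z$ has non-negative imaginary part and modulus at most $\|\psi\|^2/2y$, so it is the Cauchy transform of a finite positive measure. Since $\partial_y\ell=\Re\bra g\ket\ge0$ and $\ell\le y+\|\psi\|^2/2y$, this measure has a density, with the bound stated in \eqref{rep}. To find its mass, integrate \eqref{ric}:
$$
2y\,a(x,iy)=-i\int_0^\infty2ye^{-2ys}(\bar\psi+\psi a^2)(x+s)\,ds .
$$
As $y\to\infty$ we have $\bra|\psi a^2|^2\ket\to0$ by dominated convergence, so the right side tends to $-i\bar\psi$ in mean square. Thus $y(\ell(iy)-y)\to\|\psi\|^2/2$.
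\end{proof}

Let $\E_N$ be defined as in \eqref{defE}, with the sum restricted to $n<N$, and let $\E_\infty=\E$. By \eqref{rep},
\begin{equation}\label{lin}
\E_N(\psi)=\frac2\pi\int W_N\,\ell,\qquad \E(\psi)=\frac2\pi\int W\ell,
\end{equation}
where
$$
W_N(E)=c_N-\sum_{n<N}\sum_\pm\frac{\pi\vt\,y_n}{y_n^2+(E\pm h)^2},\qquad c_N=\ln\vt+\sum_{n<N}\frac1{n+\frac12}.
$$
The bounded functions $W_N\ge\ln\vt$ increase with $N$ to
$$
W(E)=\ln\vt+w_t(E/\vt).
$$
Moreover, $\ell$ belongs to the convex set
$$
\mathcal A=\big\{\ell\in L^1\cap L^\infty:\ \ell\ge0,\ \ \nu_y:=1-\hl e^{-y\hl}\ell\ge0\ \text{ for all }y>0\big\},
$$
because $\nu_y(E)=\Re k'(E+iy)$. We shall minimize $\int W\ell$ over all of $\mathcal A$.

\subsection{The dual problem}

Given $(A,B)$, we define the set of gaps $\Omega$, their number $n$, and a polynomial $Q$ as follows:
$$
\begin{array}{llll}
A=B=0:&\Omega=\emptyset,&n=0,&Q=1,\\
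A=0<B:&\Omega=(-B,B),&n=1,&Q=z^2-B^2,\\
0<A<B:\ &\Omega=\{A<|E|<B\},\ &n=2,\ &Q=(z^2-A^2)(z^2-B^2).
\end{array}
$$
Let $\Sigma=\R\setminus\overline\Omega$. In the upper half-plane we choose the branch $\sqrt Q\sim z^n$.

\begin{Lemma}\label{lem:obst}
There are a pair $(A,B)$ and a continuous function $\varphi\in H^{1/2}(\R)$ such that $\hl\varphi$ is bounded and, with $U=W+\hl\varphi$,
$$
\varphi>0\text{ on }\Omega\setminus\{0\},\quad\varphi=0\text{ on }\Sigma,\quad U=0\text{ a.e. on }\Omega,\quad U>0\text{ a.e. on }\Sigma .
$$
One has $B=0$ if and only if $W\ge0$. If $t\le t_*$, then $A=0$.
\end{Lemma}

\begin{proof}
If $W\ge0$, take $\varphi=0$ and $A=B=0$. Otherwise $W(E_0)<0$ at $E_0=\vt x_t$. With $W_\pm=\max\{\pm W,0\}$, we minimize the convex functional
$$
\tfrac12(\varphi,\hl\varphi)+\int\big(W_+|\varphi|-W_-\varphi\big)
$$
over real $\varphi\in H^{1/2}$. For any unit interval $I$, the double integral formula for $(\varphi,\hl\varphi)$ gives $\int W_-\varphi\le C_I(\varphi,\hl\varphi)^{1/2}+\|W_-\|_1\int_I|\varphi|$. Choose $I$ such that $W\ge2\|W_-\|_1$ on $I$. Then minimizing sequences are bounded in $L^1\cap H^{1/2}$, and a minimizer exists. We may take it non-negative and even. Its variational inequality says that $U$ is a function with $0\le U\le2W_+$, and that $U=0$ a.e. on $\{\varphi>0\}$. In particular $\varphi\not\equiv0$.

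For $\varphi_y=e^{-y\hl}\varphi$ we have
\begin{equation}\label{poi}
\varphi_y-\varphi=\int_0^ye^{-s\hl}(W-U)\,ds .
\end{equation}
Hence $\varphi_y\to\varphi$ locally uniformly, and $\varphi$ is continuous. On $\{\varphi=0\}$ the left side is non-negative, so $\hl\varphi\le0$ a.e. there. Thus $\hl\varphi\le W_-$ a.e., which gives $\varphi\le\varphi_y+Cy$ and shows that $\varphi$ vanishes at infinity. Dividing \eqref{poi} by $y$, we also find
\begin{align}\label{pos}
\lim_{y\to0}y^{-1}(\varphi_y-\varphi)(E)&=W(E)&&\text{if }\varphi(E)>0,\\
\label{zero}
J(E):=\int_0^\infty\mathsf k(E,s)\varphi(s)\,ds&\le W(E)&&\text{if }\varphi(E)=0,
\end{align}
where $\pi\,\mathsf k(E,s)=(E-s)^{-2}+(E+s)^{-2}$. As a function of $E$, this kernel increases on $[0,s)$ and decreases on $(s,\infty)$. By \eqref{zero}, $\varphi(E_0)>0$.

Let $E_1\ge0$ be a zero of $\varphi$. Put $I=(E_1,\infty)$ if $E_1>E_0$, and $I=[0,E_1)$ if $E_1<E_0$. We claim that $\varphi=0$ on $I$. If not, $\varphi|_I$ has a positive maximum at some $E\in I$. The set $\{|s|\in I\}$ contributes at most $\varphi(E)$ to the Poisson integral $\varphi_y(E)$. Therefore \eqref{pos} and \eqref{zero} give
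$$
W(E)\le\int_{\R_+\setminus I}\mathsf k(E,s)\varphi(s)\,ds\le\int_{\R_+\setminus I}\mathsf k(E_1,s)\varphi(s)\,ds\le W(E_1).
$$
This contradicts Lemma~\ref{lem:w}.

It follows that $\{E\ge0:\varphi(E)>0\}$ is an interval containing $E_0$. Call its end points $A<B$. We have $B<\infty$, since an element of $H^{-1/2}$ cannot equal $-W$ on a half-line. Finally, let $0\le E\in\Sigma$, and let $E_1\in\{A,B\}$ be the nearest end point. Then $\hl\varphi(E)=-J(E)$ and $0\le J(E)\le J(E_1)\le W(E_1)<W(E)$. So $\hl\varphi$ is bounded and $U>0$ on $\Sigma$.
\end{proof}

For the rest of this section $(A,B)$ is the pair of Lemma~\ref{lem:obst}, and $\psi_*$ and $\T$ are defined with this pair. Let $k_*$ and $\ell_*$ belong to $\psi_*$.

\begin{Lemma}\label{lem:dual}
The function $\ell_*$ vanishes on $\Sigma$, and $\Re k_*'(E+iy)\to0$ locally uniformly on $\Omega$ as $y\to0$. Moreover, $\ell_*$ is the unique minimizer of $\int W\ell$ in $\mathcal A$.
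\end{Lemma}

\begin{proof}
For $n\le1$ we have $k_*=\sqrt{z^2-B^2}$, which gives the first two claims. For $n=2$, the function $\psi=\psi_*$ satisfies
\begin{equation}\label{ode}
\psi''=4\beta\psi,\qquad |\psi'|^2=4\beta^2-4A^2B^2,\qquad\text{where }\ 2\beta=|\psi|^2-A^2-B^2 .
\end{equation}
Put $P=z^2+\beta$ and $P_\pm=\psi_*z\pm i\psi_*'/2$. Then $P^2-P_+P_-=Q$, and by \eqref{ode} the functions $P_\pm/(P+\sqrt Q)$ solve the two equations \eqref{ric}. For large $|z|$ they are small, so they equal $a$ and $b$. By analyticity, $g=P/\sqrt Q$ and $f_\pm=P_\pm/\sqrt Q$ for all $z$. On $\Omega$ the boundary value of $g$ is imaginary. On $\Sigma$ it is real, and $f_-=\overline{f_+}$. Hence $g\ge1$ and $|a|^2=(g-1)/(g+1)<1$ there, uniformly in $x$, and \eqref{lab} gives $\ell_*=0$.

For $\ell\in\mathcal A$ we have $\int\ell\,\hl\varphi=\lim_{y\to0}\int\varphi\,(1-\nu_y)$, and therefore
\begin{equation}\label{dual}
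\int W\ell=-\int\varphi+\int U\ell+\lim_{y\to0}\int\varphi\,\nu_y\ \ge\ -\int\varphi .
\end{equation}
Equality holds for $\ell_*$, by dominated convergence and the bound $|k_*'(E+iy)|\le C|Q(E)|^{-1/2}$ on $\Omega$.

Suppose that equality holds for some $\ell\in\mathcal A$. Then $\ell=0$ a.e. on $\Sigma$, and $\hl\ell=1$ on $\Omega\setminus\{0\}$ in the sense of distributions. Also $\ell\in H^{1/2}$, since $\int\ell\,\hl e^{-y\hl}\ell\le\int\ell$. The same is true of $\ell_*$. Functions in $H^{1/2}$ supported in $\overline\Omega$ can be approximated by elements of $C_c^\infty(\Omega\setminus\{0\})$, because $\Omega$ is a finite union of intervals and points have zero capacity. Hence $(\ell-\ell_*,\hl(\ell-\ell_*))=0$, and $\ell=\ell_*$.
\end{proof}

\subsection{Recovering the order parameter}

The next lemma is of a classical type \cite{DJ,Cr}. We need it without any bound on $\psi$.

\begin{Lemma}\label{lem:inv}
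Let $\psi\in L^2_{\rm loc}(\R)$. Suppose that, for almost every $x$, one has $a(x,E+i0)=\overline{b(x,E+i0)}$ for a.e. $E\in\Sigma$, and the boundary measure of $\Re g(x,\cdot)$ vanishes on $\Omega$. Then $\psi\in\T$.
\end{Lemma}

\begin{proof}
Fix such an $x$ and let $g_\theta=g+\frac12(e^{i\theta}f_++e^{-i\theta}f_-)$. Then
$$
\frac2{g_\theta}=\frac{1-e^{i\theta}a}{1+e^{i\theta}a}+\frac{1-e^{-i\theta}b}{1+e^{-i\theta}b}.
$$
So $\Re g_\theta>0$, and $\arg g_\theta=0$ a.e. on $\Sigma$. Since $g_\theta+g_{\theta+\pi}=2g$, the boundary measure of $\Re g_\theta$ vanishes on $\Omega$. Thus the Herglotz function $ig_\theta$ is real analytic and increasing in each gap. In the closure of the $m$-th gap there is therefore a point $E_m$ such that, within this gap, $\arg g_\theta=\pi/2$ to its left and $\arg g_\theta=-\pi/2$ to its right. A bounded harmonic function is determined by its boundary values, so
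$$
g_\theta(z)=c\,Q(z)^{-1/2}\prod_{m=1}^n(z-E_m)
$$
with $c>0$. Integrating \eqref{ric} over a unit interval shows that $a,b\to0$ as $z\to i\infty$, and hence $c=1$.

Now take Fourier coefficients in $\theta$. We find that $P=\sqrt Q\,g$ is a monic polynomial of degree $n$, and that $P_\pm=\sqrt Q\,f_\pm$ are polynomials of degree less than $n$. If $n=2$, then also $P(0)\le-A^2$. By continuity this holds for all $x$. The coefficients are absolutely continuous in $x$, and we compare them in \eqref{eil}.

For $n=0$ we get $\psi=0$. For $n=1$ we get $P=z$, $P_-=\psi=\overline{P_+}$, $\psi'=0$ and $|\psi|=B$. For $n=2$ we get
$$
P=z^2+\beta,\qquad P_+=\bar\psi z+\tfrac i2\bar\psi',\qquad P_-=\psi z-\tfrac i2\psi',
$$
together with \eqref{ode} and $\Im(\bar\psi\psi')=0$. After multiplication by a constant phase, $\psi(0)$ and $\psi'(0)$ are real. Since $\beta<0$, \eqref{ode} gives $\beta\le-AB$, that is, $|\psi|\le B-A$. So $(\psi(0),\psi'(0))$ lies on the closed curve traced out by $(\psi_*,\psi_*')$. Uniqueness for the second order equation in \eqref{ode} completes the proof.
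\end{proof}

We prove Theorem~\ref{thm:main} in a stable form, which is needed in Section~\ref{sec:weak}. Let $\dist_R$ denote the distance in $L^2(-R,R)$.

\begin{Proposition}\label{prop:stab}
Let $\psi_i$ be stationary fields and let $N_i\to\infty$, where $N_i=\infty$ is allowed. Then $\liminf\E_{N_i}(\psi_i)\ge\E(\psi_*)$. If $\E_{N_i}(\psi_i)\to\E(\psi_*)$, then $\Ex\dist_R(\psi_i,\T)^2\to0$ for every $R>0$.
\end{Proposition}

\begin{proof}
We may pass to subsequences and assume that $\E_{N_i}(\psi_i)$ is bounded above. For any $K$ there is a compact interval outside of which $W_N\ge K$ for all large $N$. Also $\|\ell_i\|_\infty\le C\|\ell_i\|_1^{1/2}$ by \eqref{rep}. Hence the $\ell_i$ are bounded in $L^1\cap L^\infty$ and tight, and a subsequence converges weakly in $L^1$ to some $\ell\in\mathcal A$. For each fixed $N$ we have $\frac2\pi\int W_N\ell\le\liminf\E_{N_i}(\psi_i)$. Letting $N\to\infty$ and using Lemma~\ref{lem:dual} proves the first claim.

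Under the hypothesis of the second claim, $\ell=\ell_*$. Thus $\|\psi_i\|\to\|\psi_*\|$, and $k_i\to k_*$ locally uniformly. Exhaust $\Sigma$ and $\Omega$ by compact sets $\Sigma_m$ and $\Omega_m$, and let
$$
Y_m(\psi)=\int_{-m}^m\Big(\int_{\Sigma_m}|a-\bar b|^2\,dE+\int_{\Omega_m}\Re g\,dE\Big)dx,
$$
where the integrands are evaluated at $(x,E+i\eta_m)$. The function $k_*$ is real on $\Sigma$ and analytic across it. So $\ell_*/y-\Re k_*'\to0$ on $\Sigma_m$ as $y\to0$, while $\Re k_*'\to0$ on $\Omega_m$. By Lemma~\ref{lem:lyap} we can choose $\eta_m\to0$ such that $\limsup_i\Ex\,Y_m(\psi_i)<4^{-m}$ for every $m$.

It is enough to consider $R$ that are multiples of a period of $\psi_*$. Let $S(\psi)=\max_{\chi\in\T}\Re\int_{-R}^R\bar\chi\psi\ge0$. Then
$$
\Ex\dist_R(\psi_i,\T)^2=2R\|\psi_i\|^2+2R\|\psi_*\|^2-2\,\Ex\,S(\psi_i).
$$
So it suffices to show that, for every $\eta>0$, the probability of the event $S(\psi_i)\le2R\|\psi_*\|^2-\eta$ tends to zero.

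Suppose that it stays bounded below along a subsequence. By Markov's inequality this event contains a sample $\chi_i$ with $\int_{-m}^m|\chi_i|^2\le C4^m$ for all $m$ and $Y_m(\chi_i)\le C2^{-m}$ for all $m\le m_i$, where $m_i\to\infty$. A subsequence converges weakly in $L^2_{\rm loc}$ to some $\chi$. By Fatou's lemma, $\sum_mY_m(\chi)<\infty$. Hence $\chi$ satisfies the hypotheses of Lemma~\ref{lem:inv}, so $\chi\in\T$ and $S(\chi)=2R\|\psi_*\|^2$. This contradicts the weak lower semicontinuity of $S$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Proposition~\ref{prop:stab} to a constant sequence. It shows that $e_*=\E(\psi_*)$ and, since $\T$ is compact, that every minimizer lies in $\T$ almost surely. Conversely, the spatial mean of $\psi a$ is the same for all $\psi\in\T$, so every stationary field in $\T$ has $k=k_*$. The set $\T$ determines $(A,B)$.
\end{proof}

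\begin{proof}[Proof of Theorem~\ref{thm:phases}]
By Lemma~\ref{lem:obst}, $B=0$ if and only if $\ln(1/\vt)\le\kappa_1(t)$. If $t\le t_*$, then $A=0$ and $\kappa_1(t)=\kappa^{\rm u}(t)=w_t(0)$, and there is nothing more to prove.

Let $t>t_*$. For $s>0$ put $\chi_s(E)=\arcosh(s/|E|)$ on $|E|<s$, and $\chi_s=0$ elsewhere. Its harmonic extension is $\ln|(s+\sqrt{s^2-z^2})/z|$, with $\Re\sqrt{s^2-z^2}>0$. Taking the normal derivative, we obtain
$$
\hl\chi_s=\pi\delta_0-\frac{s\,1_{|E|>s}}{|E|\sqrt{E^2-s^2}} .
$$
We pair this with mollifications of $\varphi$ and pass to the limit, which gives
$$
\int W\chi_s=\int U\chi_s-\pi\varphi(0)+\int_{|E|>s}\frac{s\,\varphi(E)\,dE}{|E|\sqrt{E^2-s^2}} .
$$
If $A>0$ or $B=0$, the right side is positive for all $s$. If $A=0<B$, it equals $-\pi\varphi(0)\le0$ at $s=B$. Since $w_t$ decreases near $0$, the infimum defining $\kappa^{\rm u}(t)$ is attained at some $s>0$, and it exceeds $\min w_t=\kappa_1(t)$. Hence $A=0<B$ if and only if $\ln\vt+\kappa^{\rm u}(t)\le0$.
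\end{proof}

\section{The small coupling limit}\label{sec:weak}

In this section $\lambda$ is small and $L$ is large depending on $\lambda$. Constants $C$ do not depend on $\lambda$ or $L$.

\subsection{Reduction to a determinant}

Let $v=-V$, $\mathfrak h=L^2(\R^d,v(r)dr)$ and $e_p(r)=e^{ip\cdot r}$. By Assumption~\ref{as}, the operator $\V=\int|e_{\sqrt\mu\omega}\ket\bra e_{\sqrt\mu\omega}|\,d\sigma$ on $\mathfrak h$ has the simple largest eigenvalue $1$, with normalized eigenvector $j$. The function $\tilde\jmath(p)=\bra e_p,j\ket$ is real, is bounded together with all its derivatives, and equals $1$ for $p^2=\mu$.

Let $\xi_p=(p^2-\mu)/T_c$ and $\xi=\xi_{-i\nabla}$. We use the trace $\tau=(\varrho T_cL^d)^{-1}\Tr$. The Schatten norms $\|\cdot\|_1$, $\|\cdot\|_2$ and the rank are normalized accordingly. We write $\tau_p$ for the correspondingly normalized sum over $p\in(2\pi/L)\mathbb Z^d$. As $L\to\infty$ it turns into
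\begin{equation}\label{meas}
\int_{-\mu/T_c}^\infty d\xi\,(1+T_c\xi/\mu)^{d/2-1}\int d\sigma(\omega),\qquad p=\sqrt{\mu+T_c\xi}\;\omega .
\end{equation}
For integrands that are $O((1+|\xi|)^{-2})$, this becomes $\int_\R d\xi\int d\sigma$ as $\lambda\to0$.

Let $\Phi(r,X)=\sum_q\Phi_q(r)e^{iq\cdot X}$ have period $\eps L$ in $X$, with $\|\Phi\|^2=\sum_q\|\Phi_q\|_{\mathfrak h}^2<\infty$. Define operators by
$$
(\Delta f)(x)=\int v(r)\Phi\big(r,\eps(x-\tfrac r2)\big)f(x-r)\,dr,\quad
\bD=\begin{pmatrix}0&\Delta\\ \Delta^*&0\end{pmatrix},\quad
H_0=\begin{pmatrix}\xi&0\\0&-\xi\end{pmatrix}.
$$
The matrix element of $\Delta$ from $p$ to $p+\eps q$ is $\bra e_{p+\eps q/2},\Phi_q\ket$. Put
$$
G_0=(H_0-z)^{-1},\qquad G=(H_0+\bD-z)^{-1},\qquad Z=\bD G_0 .
$$
Let $E$ be bounded and $y$ bounded below. For $L\ge1/T_c$, the function $|\xi_p\pm z|$ varies by at most a constant factor over a lattice cell, so \eqref{meas} gives
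\begin{equation}\label{hs}
\|G_0\|_2^2\le Cy^{-1/2},\qquad \|\bD G_0\|_2^2+\|G_0\bD\|_2^2\le C\|\Phi\|^2y^{-1/2}.
\end{equation}

In terms of the regularized determinant, let
$$
u_\Phi(z)=\frac{\ln|{\det}_2(1+Z)|}{\varrho T_cL^d},\qquad m_\Phi(z)=\tau(G-G_0)=\tau(G_0\bD G\bD G_0).
$$
The last equality holds because $G_0\bD G_0$ is off-diagonal. Carleman's inequality and differentiation of the determinant give
\begin{equation}\label{um}
u_\Phi\le\tfrac12\|Z\|_2^2,\qquad u_\Phi(z)=-\int_y^\infty\Im m_\Phi(E+is)\,ds,\qquad |m_\Phi|\le C\|\Phi\|^2y^{-3/2}.
\end{equation}
With $z_n=h+iy_n$, define
$$
\G(\Phi)=\frac{\|\Phi\|^2}{2\lambda\varrho}-2\vt\sum_{n\ge0}u_\Phi(z_n).
$$

\begin{Lemma}\label{lem:gibbs}
One has $\inf F=\inf\G$. The same is true if $\Gamma$ is restricted to be translation invariant and $\Phi$ to be independent of $X$. Moreover, $F(\Gamma)\ge\G(\Phi_\Gamma)$ for $\Phi_\Gamma(r,\eps X)=-2\lambda T_c^{-1}\alpha(X+\frac r2,X-\frac r2)$, and $\psi_\Gamma=\bra j,\Phi_\Gamma\ket_{\mathfrak h}$.
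\end{Lemma}

\begin{proof}
Let $F_0$ be $F$ without the interaction term. Completing the square gives
$$
F(\Gamma)=\min_\Phi\Big[F_0(\Gamma)+2\Re\tau(\Delta^*\alpha)+\frac{\|\Phi\|^2}{2\lambda\varrho}\Big],
$$
with the minimum at $\Phi_\Gamma$. It remains to see that, for fixed $\Delta$, the infimum over $\Gamma$ of the first two terms is $-2\vt\sum_nu_\Phi(z_n)$. If $\Delta$ has finitely many non-zero matrix elements, the Gibbs variational principle gives the value
$$
-\vt\,\tau\Big[\ln\cosh\frac{H_0+\bD-h}{2\vt}-\ln\cosh\frac{H_0-h}{2\vt}\Big],
$$
and we use $\cosh(x/2\vt)=\prod_{n\ge0}(1+x^2/y_n^2)$. The Gibbs state is translation invariant if $\Delta$ is. At fixed $\lambda$ and $L$, both expressions are continuous in the Hilbert--Schmidt norm of $\Delta$. For the infimum this follows from $\Tr\alpha\alpha^*\le\Tr\gamma_+\le C_{\lambda,L}(1+F_0)$. For the series it follows because its terms are continuous and locally uniformly $O(n^{-2})$.
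\end{proof}

\subsection{Evaluation of the high frequencies}

For $n\ge N$ we replace $u_\Phi(z_n)$ by its upper bound in \eqref{um}. This gives
\begin{equation}\label{split}
\G(\Phi)\ge\Q_N(\Phi)-2\vt\sum_{n<N}u_\Phi(z_n),\qquad \Q_N(\Phi)=\frac{\|\Phi\|^2}{2\lambda\varrho}-\vt\sum_{n\ge N}\|Z(z_n)\|_2^2 .
\end{equation}
For periodic $\psi$ on $\R^d$, let $\|\psi\|^2$ be the mean of $|\psi|^2$. Let $\Pi$ be the orthogonal projection onto the functions $\Phi=j(r)\psi(X)$ with $\psi_q=0$ for $|\eps q|>\sqrt\mu$. Let $\K_M$ be the set of $\eps L$-periodic $\psi$ with $|\psi|\le M$ and $\psi_q=0$ for $|q|>M$.

\begin{Lemma}\label{lem:high}
Fix $K,M>0$, and fix $N$ with $c_N\ge1$. Uniformly in $\Phi$ and in $\psi\in\K_M$,
\begin{align}\label{qlow}
\Q_N(\Phi)&\ge(c_N-o(1))\|\Phi\|^2+K\|\Phi-\Pi\Phi\|^2,\\
\label{qup}
\Q_N(j\psi)&=c_N\|\psi\|^2+o(1).
\end{align}
\end{Lemma}

\begin{proof}
Consider the operators on $\mathfrak h$
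$$
\B=\frac1{2\varrho}\int\frac{|e_p\ket\bra e_p|}{K_{T_c}(p)}\frac{dp}{(2\pi)^d},\qquad \B_\pm=2\vt\sum_{n\ge N}\tau_p\frac{|e_p\ket\bra e_p|}{|\xi_p\mp z_n|^2}.
$$
By \eqref{tc} and the Birman--Schwinger principle, $\|\B\|=(2\lambda\varrho)^{-1}$. If $\Theta_q$ denotes multiplication by $e^{i\eps q\cdot r/2}$, then
\begin{equation}\label{qform}
\Q_N(\Phi)=\frac12\sum_q\sum_\pm\big\bra\Theta_{\pm q}\Phi_q,(\|\B\|-\B_\pm)\Theta_{\pm q}\Phi_q\big\ket .
\end{equation}
As $L\to\infty$, the sums $\B_\pm$ converge in norm to the corresponding integrals; large $p$ are controlled by Parseval's identity and the boundedness of $v$. Since $2\vt\sum_{n\ge0}(x^2+y_n^2)^{-1}=\tanh(x/2\vt)/2x$, the function
$$
2\vt\sum_{n\ge N}\frac1{|\xi\mp z_n|^2}-\frac{\tanh(\xi/2)}{2\xi}
$$
is $O((1+|\xi|)^{-2})$, and by Frullani's formula its integral is $-c_N$. Hence \eqref{meas} gives
$$
\B_\pm=\B-c_N\V+o(1)
$$
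in norm. As $p\mapsto e_p$ is Lipschitz, we also have $\B=\V\ln(1/T_c)+O(1)$. So the gap below the largest eigenvalue of $\B$ tends to infinity, and the corresponding eigenvector is $j+O(1/\ln(1/T_c))$.

For $|q|\le M$ we have $\Theta_qj=j+O(T_c)$. The expectation of $\|\B\|-\B$ in this vector is therefore $O(1/\ln(1/T_c))$, and \eqref{qup} follows.

For every fixed $K'$ we further obtain $\|\B\|-\B_\pm\ge c_N+K'(1-|j\ket\bra j|)-o(1)$. To prove \eqref{qlow} it thus suffices to show that
$$
\mathcal D_q:=1-\tfrac12\sum_\pm|\Theta_{\pm q}j\ket\bra\Theta_{\pm q}j|\ \ge\ c\,\big(1-1_{|\eps q|\le\sqrt\mu}\,|j\ket\bra j|\big)
$$
for some $c>0$. Since $vj^2$ is a probability density,
$$
\mathcal D_q\ge\tfrac12\Big(1-\Big|\int vj^2e^{i\eps q\cdot r}dr\Big|\Big)\ge c'\min\{1,|\eps q|^2\}.
$$
By the triangle inequality, $1-|j\ket\bra j|\le2\mathcal D_q+C|\eps q|^2$. These two bounds imply the claim.
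\end{proof}

\subsection{Evaluation of the low frequencies}

With a periodic function $\psi$ on $\R^d$ we associate the stationary field $x\mapsto\psi(X+x\omega)$, where $X$ is uniform in a period cell and $\omega$ has law $\sigma$. This defines $k$, $\ell$, $\E_N(\psi)$ and $\E(\psi)$. By \eqref{ric}, the function $a$ of a reflected potential is $-\overline{b(-x,-\bar z)}$. Our field is reflection invariant in law, so \eqref{lab} gives $\ell(-\bar z)=\ell(z)$, and
\begin{equation}\label{EN}
\E_N(\psi)=c_N\|\psi\|^2-4\pi\vt\sum_{n<N}(\ell(z_n)-y_n).
\end{equation}

\begin{Lemma}\label{lem:qc}
For fixed $M$ and $z$, one has $u_{j\psi}(z)=2\pi(\ell(z)-y)+o(1)$ uniformly in $\psi\in\K_M$.
\end{Lemma}

\begin{proof}
Here $\|\bD\|\le CM$. For large $y$ the series $m_{j\psi}=\sum_{n\ge1}\tau[G_0(\bD G_0)^{2n}]$ therefore converges geometrically, uniformly in $\lambda$, $L$ and $\psi$. Its $n$-th term is a sum of two $2n$-linear forms, one for each diagonal block, whose arguments alternate between $\psi$ and $\bar\psi$. The product of the Fourier coefficients at $q_1,\dots,q_{2n}$, with $\sum q_i=0$, is multiplied by
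$$
\tau_p\prod_{i=0}^{2n}\frac1{\pm(-1)^i\xi_{p+\eps\bar q_i}-z}\ \prod_{i=1}^{2n}\tilde\jmath\big(p+\tfrac\eps2(\bar q_{i-1}+\bar q_i)\big),\qquad\bar q_i=q_1+\dots+q_i .
$$
We have
\begin{equation}\label{shift}
\xi_{p+\eps q}=\xi_p+\frac{p\cdot q}{\sqrt\mu}+\frac{T_cq^2}{4\mu}.
\end{equation}
So for bounded $q_i$, the summand and all its $q$-derivatives are $O((1+|\xi_p|)^{-3})$. By \eqref{meas}, the multiplier converges locally uniformly, with all derivatives, to
\begin{equation}\label{mult}
\int d\sigma(\omega)\int_\R d\xi\prod_{i=0}^{2n}\frac1{\pm(-1)^i(\xi+\omega\cdot\bar q_i)-z}.
\end{equation}
Multiply the difference by a smooth cutoff that equals $1$ where all $|q_i|\le M$. Its Fourier transform then tends to zero in $L^1$. Since $|\psi|\le M$, replacing the multiplier by \eqref{mult} changes the form by at most $M^{2n}o(1)$.

The forms with multiplier \eqref{mult} are $2\pi$ times the terms of the Neumann series for the mean trace of the resolvent kernel of $D$ on the diagonal. This series converges for large $y$, since the free kernel is bounded by $e^{-y|x-x'|}$. The kernel of $(D-z)^{-1}$ is built from the two decaying solutions, and at $(x+0,x)$ it equals
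$$
\frac i{1-ab}\begin{pmatrix}1&b\\a&ab\end{pmatrix},
$$
whose trace is $ig$. By Lemma~\ref{lem:lyap}, we conclude that $m_{j\psi}-2\pi i(k'-1)=o(1)$ for large $y$, locally uniformly in $z$.

By \eqref{um} and \eqref{rep}, these differences are analytic in the upper half-plane and bounded by $Cy^{-3/2}$ when $E$ is bounded and $y$ is bounded below. Vitali's theorem extends the convergence to all $z$. Now integrate as in \eqref{um}.
\end{proof}

An almost minimizer need not be bounded or band limited. To reduce to that case, we show that $u_\Phi$ is continuous in the weak seminorm
$$
[\Phi]=\|G_0(i)\,\bD\,G_0(i)\|_1\le C\|\Phi\| .
$$

\begin{Lemma}\label{lem:cont}
Fix $z$. For every $\eta>0$ one has $u_\Phi(z)\le\eta\|\Phi\|^2+C_\eta$. On every ball $\|\Phi\|\le C$, the map $\Phi\mapsto u_\Phi(z)$ is uniformly continuous with respect to $[\,\cdot\,]$, uniformly in $\lambda$ and $L$.
\end{Lemma}

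\begin{proof}
Since $\Im G\ge0$, we have $\Im m_\Phi\ge-y\|G_0\|_2^2$. By \eqref{hs} and \eqref{um}, for large $Y$,
$$
u_\Phi(z)\le u_\Phi(E+iY)+CY^{3/2}\le CY^{-1/2}\|\Phi\|^2+CY^{3/2}.
$$
This is the first claim.

For the second, let $z$ range over a compact set, let $Y\ge1$, and write
$$
G(z)=G_0(iY)\,\big(1+Z(iY)\big)^{-1}\big(1+(z-iY)G(z)\big).
$$
The last factor has norm at most $CY$. The middle factor has no more singular values above $2$ than $Z(iY)$ has above $\frac12$. By \eqref{hs}, it is therefore the sum of an operator of norm at most $2$ and an operator of rank at most $CY^{-1/2}$. The resolvent $G'$ belonging to $\Phi'$ has an analogous factorization in the opposite order. Hence
$$
G-G'=G'(\bD'-\bD)G=S_1+S_2,
$$
with $\|S_1\|_1\le CY^2[\Phi-\Phi']$ and $\operatorname{rank}S_2\le CY^{-1/2}$. If $\pi_2$ projects onto the range of $S_2$, then $G-G'=\pi_2(G-G')+(1-\pi_2)S_1$. As $\|G-G'\|\le2/y$, we get
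$$
|m_\Phi(z)-m_{\Phi'}(z)|\le\|G-G'\|_1\le CY^{-1/2}+CY^2[\Phi-\Phi'].
$$
Since $Y$ is arbitrary, $m_\Phi$ is uniformly continuous in $\Phi$. The claim follows from the integral formula and the decay bound in \eqref{um}.
\end{proof}

\begin{Lemma}\label{lem:reg}
Fix $M\ge1$. If $\Pi(j\psi)=j\psi$ and $\|\psi\|\le C$, there is a $\chi\in\K_M$ with
$$
[j(\psi-\chi)]\le C'M^{-1/10},\qquad \|\psi-\chi\|^2\le2\big(\|\psi\|^2-\|\chi\|^2\big).
$$
Here $C'$ is independent of $M$, and $\lambda$ is small depending on $M$. If $\psi$ is constant, so is $\chi$.
\end{Lemma}

\begin{proof}
Let $\zeta$ be a probability density whose characteristic function $\hat\zeta$ is smooth, non-negative and supported in the unit ball. Let $\zeta_M=M^d\zeta(M\cdot)$, $\psi^<=\psi1_{|\psi|\le M}$ and $\chi=\zeta_M*\psi^<$. The second inequality follows from $\|\psi-\psi^<\|^2=\|\psi\|^2-\|\psi^<\|^2$ and $\|\psi^<-\chi\|^2\le\|\psi^<\|^2-\|\chi\|^2$.

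Write $\psi-\chi=\phi_1+\phi_2$, with $\phi_1=\zeta_M*(\psi-\psi^<)$ and $\phi_2=\psi-\zeta_M*\psi$. The mean of $|\phi_1|$ is at most $C/M$. The operator $\Delta$ belonging to $j\phi_1$ is an integral, against $vj\,dr$, of multiplication by $\phi_1(\eps\,\cdot)$ placed between two translations. Factorizing $\phi_1$ into two square roots and using the Schwarz inequality for Schatten norms, we get $[j\phi_1]\le C/M$.

Now let $\bD$ belong to $j\phi_2$, and let $1_K$ be the projection onto $|\xi|\le K$, where $K\ge1$. By \eqref{hs}, $\|(1-1_K)G_0(i)\|_2^2\le2\|G_0(iK)\|_2^2\le CK^{-1/2}$. Hence
$$
[j\phi_2]\le CK^{-1/4}+C\|1_K\bD1_K\|_2 .
$$
Suppose that $|\xi_p|\le K$ and $|\xi_{p+\eps q}|\le K$, with $0<|\eps q|\le\sqrt\mu$. By \eqref{shift}, the cosine of the angle between $p$ and $q$ is within $CK/|q|$ of $-\eps|q|/2|p|$. For small $\lambda$ the latter number has modulus at most $2/3$. In each dimension $d\le3$, such directions have $\sigma$-measure at most $CK/|q|$. So the normalized number of these $p$ is at most $CK^2/|q|$, and
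$$
\|1_K\bD1_K\|_2^2\le CK^2\sum_{q\ne0}\frac{(1-\hat\zeta(q/M))^2}{|q|}|\psi_q|^2\le\frac{CK^2}M .
$$
Choose $K=M^{2/5}$.
\end{proof}

\subsection{Bounds on the free energy}

\begin{Proposition}\label{prop:bounds}
\begin{itemize}
\item[(a)] If $\psi\in C^1(\R^d)$ is periodic with respect to a cubic lattice, then $\inf F\le\E(\psi)+o(1)$. For constant $\psi$, translation-invariant states suffice.
\item[(b)] Fix $M\ge1$, and fix $N$ with $c_N\ge1$. For every state with $F(\Gamma)\le1$ there is a $\chi\in\K_M$ with $\|\chi\|\le C$ and
\begin{equation}\label{lower}
F(\Gamma)\ge\E_N(\chi)+\tfrac12\|\psi_\Gamma-\chi\|^2-r_{N,M}-o(1).
\end{equation}
Here $C$ is independent of $N$ and $M$, the errors are uniform in $\Gamma$, and $r_{N,M}\to0$ as $M\to\infty$ for each $N$. If $\Gamma$ is translation invariant, $\chi$ is constant.
\end{itemize}
\end{Proposition}

\begin{proof}
(a) Let $\chi$ be a Fej\'er mean of $\psi$, dilated by a factor $1+O(1/\eps L)$ so that it has period $\eps L$. We estimate the loss in \eqref{split} for $\Phi=j\chi$, with constants that depend only on the $C^1$ norm of $\psi$. Let $z=h+iy$ with $y$ large, so that $\|Z\|\le C/y\le\frac12$. Odd powers of $Z$ are off-diagonal, and expanding the determinant gives
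$$
\tfrac12\|Z\|_2^2-u_\Phi(z)\le\tfrac14\|Z+Z^*\|_2^2+\|Z\|^2\|Z\|_2^2 .
$$
Now $Z+Z^*=G_0(\bar z)(H_0\bD+\bD H_0-2h\bD)G_0(z)$. By \eqref{shift}, the matrix elements of the middle factor between $p$ and $p+\eps q$ are bounded by $C(1+|p|)(1+|q|)|\chi_q|$ once $\lambda$ is small. Also $(1+|p|)^2|\xi_p\pm z|^{-2}\le C/y$. By \eqref{hs}, the loss is thus at most $Cy^{-3/2}$. Summing over $n\ge N$, and using \eqref{qup}, \eqref{EN} and Lemma~\ref{lem:qc}, we find
$$
\inf F\le\G(j\chi)\le\E_N(\chi)+CN^{-1/2}+o(1).
$$
Since $a$ depends continuously on the potential, $\E_N(\chi)\to\E_N(\psi)\le\E(\psi)$ when first $L$ and then the order of the Fej\'er mean tend to infinity. Finally let $N\to\infty$.

(b) Let $\Phi=\Phi_\Gamma$, so that $\G(\Phi)\le1$. First use \eqref{split} with a fixed $N_0$ such that $c_{N_0}\ge3$. By \eqref{qlow} and the first part of Lemma~\ref{lem:cont},
$$
\|\Phi\|^2+K\|\Phi-\Pi\Phi\|^2\le C
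$$
for every $K$, once $\lambda$ is small enough, and $C$ does not depend on $K$. Write $\Pi\Phi=j\psi$. Then $\|\Phi-j\psi\|=o(1)$, and hence $\|\psi_\Gamma-\psi\|=o(1)$. Let $\chi$ be given by Lemma~\ref{lem:reg}.

Now use \eqref{split} with the given $N$. By Lemma~\ref{lem:cont} we may replace $u_\Phi$ by $u_{j\chi}$ in the finite sum, at the cost of $r_{N,M}+o(1)$. Then \eqref{qlow}, Lemma~\ref{lem:qc} and \eqref{EN} give
$$
F(\Gamma)\ge\E_N(\chi)+c_N\big(\|\psi\|^2-\|\chi\|^2\big)-r_{N,M}-o(1).
$$
The second inequality of Lemma~\ref{lem:reg} turns this into \eqref{lower}.
\end{proof}

\subsection{Proof of Theorems \ref{thm:1d} and \ref{thm:3d}}

By Proposition~\ref{prop:stab}, $\inf\E_N\to e_*$ as $N\to\infty$. Hence \eqref{lower} gives $\inf F\ge e_*-o(1)$ in every dimension. On bounded sets of constant fields, $\E_N\to\E$ uniformly by Dini's theorem. So the two parts of Proposition~\ref{prop:bounds} show that the infimum over translation-invariant states is $e^{\rm ti}+o(1)$.

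Suppose that $d=1$ or $A=0$. Then $\psi_*$ is an admissible trial function in Proposition~\ref{prop:bounds}(a), and its associated field lies in $\T$. Thus $\inf F=e_*+o(1)$. If $A=0$, then also $e_*=e^{\rm ti}$.

Consider an almost minimizing family along a sequence $\lambda_i\to0$, with $L_i$ growing fast enough. In \eqref{lower} we can let $N_i,M_i\to\infty$ so slowly that the errors tend to zero. This gives functions $\chi_i$ with
$$
\limsup_{i\to\infty}\Big(\E_{N_i}(\chi_i)+\tfrac12\|\psi_{\Gamma_i}-\chi_i\|^2\Big)\le e_* .
$$
By Proposition~\ref{prop:stab}, $\|\psi_{\Gamma_i}-\chi_i\|\to0$ and $\Ex\dist_R(\chi_i,\T)^2\to0$. Since the sequence was arbitrary, the field associated with $\psi_\Gamma$ satisfies
$$
\Ex\dist_R(\psi_\Gamma,\T)^2=o(1).
$$
For $d=1$ this is \eqref{conv1}, because $\T$ is reflection invariant. This proves Theorem~\ref{thm:1d}. For $A=0$ it implies
$$
\big\||\psi_\Gamma|-B\big\|^2+\int_0^Rds\int d\sigma(\omega)\,\|\psi_\Gamma(\,\cdot+s\omega)-\psi_\Gamma\|^2=o(1).
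$$
Choosing $\theta=\arg\psi_\Gamma(X)$ and using polar coordinates, we obtain \eqref{conv3}.

It remains to prove Theorem~\ref{thm:3d}(b). For $\psi=se^{2iqX_1}$, a gauge transformation in \eqref{ric} shows that $\ell(E)=\int(s^2-(E-q\omega_1)^2)_+^{1/2}d\sigma$. By \eqref{lin},
\begin{equation}\label{plane}
\E(se^{2iqX_1})=\frac{2s^2}\pi\int d\sigma(\omega)\int_{-1}^1W(q\omega_1+sx)\sqrt{1-x^2}\,dx .
\end{equation}
Taking $q=0$, we see that $e^{\rm ti}=0$ if and only if $\ln(1/\vt)\le\kappa^{\rm ti}(t)$. If $\ln(1/\vt)>\kappa_d(t)$, then \eqref{plane} is negative for suitable $q$ and small $s$. Both \eqref{plane} and $e^{\rm ti}$ are continuous in $(\vt,h)$, so Proposition~\ref{prop:bounds}(a) gives the asserted inequality in a neighborhood.

Finally, let $t>t_*$. Then $w_t$ decreases near $0$, so the infimum defining $\kappa^{\rm ti}(t)$ is attained at some $s>0$. The density $\frac2\pi\sqrt{1-x^2}$ is that of the first coordinate of a uniform point on $\Sp^3$. Projecting this point to $\R^d$ first, we see that $\kappa^{\rm ti}(t)$ is an average of the continuous function $q\mapsto\int w_t(q\omega_1)d\sigma$ against a positive density on $(0,s)$. This function is strictly decreasing near $0$, so the average exceeds its minimum $\kappa_d(t)$. \qed

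\begin{proof}[Proof of Corollary~\ref{cor}]
For $t'<t$ we have $w_{t'}(xt'/t)\le w_t(x)$, so $\kappa_1$ is non-decreasing. Let $T\ge T_*$. If $t>t_*$, then $\ln(1/\vt)\le w(t_*)=\kappa_1(t_*)\le\kappa_1(t)$. Hence case (ii) of Theorem~\ref{thm:phases} does not occur for any $h$, and Theorem~\ref{thm:3d}(a) applies.

Let $T<T_*$. The function $\kappa^{\rm ti}$ is continuous, since $w$ is Lipschitz. It equals $w(t_*)<\ln(1/\vt)$ at $t_*$, and $\kappa^{\rm ti}(t)\ge w(t)/2\to\infty$. So $\kappa^{\rm ti}(t)=\ln(1/\vt)$ for some $t>t_*$, and Theorem~\ref{thm:3d}(b) applies to all $h$ near $t\vt$.
\end{proof}

\end{document}
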